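\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Mixing times at the discontinuous planar Potts transition, up to a quasi-polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $q>4$, the critical random-cluster model on $\Z^2$ has an ordered phase and a disordered phase. It is known that on the $n\times n$ torus its Glauber dynamics, and the Swendsen--Wang dynamics for the corresponding Potts model, mix in time $\exp(\Theta(n))$. We determine these times up to a quasi-polynomial factor: for every $q>4$ they equal $\exp\big(n/\xi+O((\log n)^C)\big)$, where $\xi$ is the correlation length of the disordered phase. The upper bound comes from a flow that carries a rough order-disorder interface rigidly around the torus, one column at a time, and so retains almost all of its entropy.
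\end{abstract}

\section{Introduction}

\subsection{Background and the model}

\subsubsection{Dynamics for the random-cluster model}

We study the time needed to pass between the two phases of the critical random-cluster model on the square lattice. Fix a real number $q>4$. A configuration on a finite graph $G$ is a set $\omega$ of \underline{open} edges, and $k(\omega)$ is its number of clusters, including isolated vertices. The critical random-cluster measure is
\begin{equation}\label{eq: weight}
\phi_G(\omega)\propto q^{|\omega|/2+k(\omega)}.
\end{equation}
It corresponds to the edge parameter $p_c=\sqrt q/(1+\sqrt q)$; see \cite{BDC,Gr}. As $G\uparrow\Z^2$, these measures converge to the free, or disordered, phase $\phi^0$. Its \underline{correlation length} $\xi$ is given by
\[
\frac1\xi=-\lim_{m\to\infty}\frac1m\log\phi^0(0\leftrightarrow m\mathbf e_1).
\]
Duminil-Copin--Gagnebin--Harel--Manolescu--Tassion \cite{DGHMT} proved that the transition is discontinuous for $q>4$, and that $\xi<\infty$ (see also \cite{DST}).

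Write $\T_n=(\Z/n\Z)^2$ and $\phi=\phi_{\T_n}$. In the \underline{Glauber dynamics}, each edge of $\T_n$ is resampled at rate one from its conditional law given the others. The Dirichlet form and spectral gap are
\[
\cE(f)=\sum_e\phi(\mathrm{Var}_e f)\quad\text{and}\quad \lambda_n=\inf_f\frac{\cE(f)}{\mathrm{Var}_\phi f},
\]
where $\mathrm{Var}_e$ is the variance given all edges other than $e$. The \underline{relaxation time} is $1/\lambda_n$. For integer $q$ we also consider the \underline{Swendsen--Wang dynamics} for the critical $q$-state Potts model. One step of this chain opens each monochromatic edge with probability $p_c$ and then gives each cluster an independent uniform color.

\subsubsection{Slow mixing at phase coexistence}

To change phase on the torus, the system must form a band of one phase inside the other. This suggests a relaxation time of the form $an^\theta e^{2\sigma n}$, where $\sigma$ is the order-disorder interface tension. The formula has long been used to interpret simulations (see \cite{BN,R}), together with the relation $2\sigma=1/\xi$ of Borgs--Janke \cite{BJ}.

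The rigorous bounds are much less precise. For large $q$, slow mixing was proved by Borgs et al.\ \cite{BCF}, and Borgs--Chayes--Tetali \cite{BCT} showed that the mixing time lies between $e^{cn}$ and $e^{Cn}$. Gheissari--Lubetzky \cite[Thm.~2]{GL} obtained the lower bound $e^{cn}$ for all $q>4$. These results determine neither the constant in the exponent nor the size of the correction to it.

The closest analogue is the low-temperature Ising model in a box with free boundary. There, Martinelli \cite{M} identified the exponential rate as the surface tension, with a correction of at most $\exp(n^{1/2+\epsilon})$. Cesi--Guadagni--Martinelli--Schonmann \cite{CGMS} obtained the rate at all subcritical temperatures. (With plus boundary there is no such barrier, and Ganguly--Gheissari \cite{GG} recently proved polynomial mixing.) The arguments of \cite{M,CGMS} move the interface through flat strips. Updating a strip of width $h$ costs $e^{Ch}$, and one expects that confining the interface to it costs $e^{cn/h^2}$. That approach therefore loses a power of $n$ in the exponent. The purpose of this paper is to avoid any such loss.

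\subsection{Main results}

Throughout, $c$ and $C$ are positive constants that depend only on $q$ and may change from line to line.

\begin{thm}\label{thm: main}
Let $q>4$. There exists $C$ such that for all large $n$,
\begin{equation}\label{eq: main}
\exp\Big(\frac n\xi-C\log n\Big)\le\frac1{\lambda_n}\le\exp\Big(\frac n\xi+(\log n)^C\Big).
\end{equation}
\end{thm}

\begin{rem}
Thm.~\ref{thm: main} confirms the predicted formula up to a quasi-polynomial factor. We do not prove that the prefactor is a power of $n$. The exponent $C$ in the upper bound depends on the bound of Dober--Glazman--Ott \cite{DGO1} for the thickness of an interface, which is our main external input.
\end{rem}

The same estimates hold for total variation mixing and for the Swendsen--Wang chain.

\begin{cor}\label{cor: SW}
The bounds in \eqref{eq: main} hold, with a larger $C$, for the mixing time of the Glauber dynamics. If $q\ge5$ is an integer, they also hold for the relaxation and mixing times of the Swendsen--Wang dynamics on $\T_n$.
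\end{cor}
\begin{proof}
Ullrich \cite{U2} showed that on a graph with $m$ edges, the ratio of the Swendsen--Wang gap to the gap of the discrete-time Glauber dynamics is between $c$ and $Cm\log m$. He also showed that the Swendsen--Wang chain has nonnegative spectrum. In both models every state has probability at least $e^{-Cn^2}$, so mixing and relaxation times differ by a factor of at most $Cn^2$ \cite[Ch.~12 and 20]{LP}.
\end{proof}

\begin{rem}
By \cite{U1}, the lower bound also applies to single-site dynamics for the Potts model. Our upper bound uses monotonicity, and we do not claim it for that chain.
\end{rem}

\subsection{Outline of the paper}

In Sec.~\ref{sec: estimates}, we state the results we need and show that the free energy of the disordered phase is a sum of local terms. In Sec.~\ref{sec: weights}, we use this to cut and glue interfaces at quasi-polynomial cost, and we bound their total weight from below. In Sec.~\ref{sec: proof}, we prove Thm.~\ref{thm: main}. For the upper bound, we create two interfaces, translate one of them around the torus, and then remove both.

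\section{Random-cluster estimates}\label{sec: estimates}

Distances are in the supremum norm, and an edge is located at its midpoint. From now on $n$ is large and
\[
r=\lceil(\log n)^2\rceil .
\]
We use the standard facts in \cite{Gr}: the FKG inequality, the domain Markov property, and the stochastic ordering $\phi_G\preceq\phi_{G'}\preceq\phi^0$ for $G\subset G'\subset\Z^2$. A dual edge $e^*$ is open when $e$ is closed. By Euler's formula, the law of the dual configuration under $\phi$ is within a constant factor of $\phi$ itself \cite{BDC}.

By the FKG inequality, $\phi^0(0\leftrightarrow m\mathbf e_1)$ is supermultiplicative in $m$, and $\phi^0(0\leftrightarrow x)^2\le\phi^0(0\leftrightarrow 2x_1\mathbf e_1)$. Therefore
\begin{equation}\label{eq: two_point}
\phi^0(0\leftrightarrow x)\le e^{-|x|/\xi}\quad\text{for all }x\in\Z^2.
\end{equation}

\subsection{Results of Dober--Glazman--Ott and K\"ohler-Schindler--Tassion}

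The \underline{tile} of an edge $e$ is the square with diagonals $e$ and $e^*$. In each tile, draw the two arcs that join midpoints of adjacent sides and avoid the open diagonal. These arcs form disjoint curves, which separate clusters from dual clusters. A curve \underline{visits} $e$ if it enters the tile of $e$.

Let $\Lambda_N$ be the graph induced by $[-N,N]^2$, and let $I_N$ be the set of edges with an endpoint in $(-N,N)^2$. The \underline{Dobrushin measure} is the critical random-cluster measure on $I_N$ when every other edge of $\Z^2$ is open if it lies in $\{x_2\ge0\}$ and closed otherwise. There is then exactly one unbounded curve, the \underline{interface} $\gamma$. For $t\in\Z$, its \underline{height} $y(t)$ is the least ordinate of an endpoint of a visited vertical edge with abscissa $t$. The following is the random-cluster version of the main theorem of \cite{DGO1}.

\begin{prop}[Dober--Glazman--Ott]\label{prop: DGO}
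Let $q>4$. There exists $\alpha$ such that, with Dobrushin probability tending to one as $N\to\infty$,
\begin{equation}\label{eq: thin}
\begin{array}{c}
\text{any two edges visited by $\gamma$ whose abscissas differ by at most $1$}\\
\text{have ordinates differing by at most $(\log N)^\alpha$.}
\end{array}
\end{equation}
Moreover, $(y(\lfloor Nt\rfloor)/\sqrt N)_{t\in[-1,1]}$ converges in law to a positive multiple of a Brownian bridge.
\end{prop}

We call $\gamma$ \underline{typical} if it satisfies \eqref{eq: thin} and
\begin{equation}\label{eq: range}
N^{0.49}\le\max_{|t|\le N}y(t)-\min_{|t|\le N}y(t)\le N^{0.51}.
\end{equation}
We will only use that, for some $N_0$ and all $N\ge N_0$, the interface is typical with probability at least $1/2$.

The second result is the case $\rho=2$ of \cite[Thm.~1]{KST}. Let $\mathcal C(a,b)$ be the event that $[-a,a]\times[-b,b]$ has a left-right open crossing.

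\begin{prop}[K\"ohler-Schindler--Tassion]\label{prop: KST}
There is an increasing homeomorphism $H$ of $[0,1]$ with the following property. Every positively associated bond percolation measure $\mathbb P$ that is invariant under the symmetries of $\Z^2$ satisfies $\mathbb P(\mathcal C(2m,m))\ge H(\mathbb P(\mathcal C(m,2m)))$ for all $m\ge1$.
\end{prop}

\subsection{The disordered phase on a torus}

In this subsection we work on $\T_M$, where $M\in\{n,10n\}$. A \underline{cross} is the union of a row and a column of vertices. Let
\[
S=\{\omega:\text{every cluster of $\omega$ is disjoint from some cross}\}.
\]
For a set $G$ of edges, let $\phi_G$ be the measure \eqref{eq: weight} with all other edges closed, and put
\begin{equation}\label{eq: Xi}
\psi_G=\phi_G(\,\cdot\mid S),\qquad \Xi(G)=\sum_{\eta\subset G,\ \eta\in S}q^{|\eta|/2+k(\eta)-M^2}.
\end{equation}
We use the same notation on the dual torus.

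\begin{lem}\label{lem: RSW}
On $\T_n$, we have $c\le\phi(S)\le1-c$.
\end{lem}
\begin{proof}
Let $m=\lfloor n/100\rfloor$ and extend the configuration periodically to $\Z^2$. Prop.~\ref{prop: KST} applies to the resulting measure and to its dual. A square of side $2m+2$ has either a left-right open crossing or a top-down dual open crossing. By symmetry and duality, $\mathcal C(m,2m)$ therefore has probability at least $c$ for both the primal and the dual configuration. The same then holds for $\mathcal C(2m,m)$.

By gluing a bounded number of crossings with the FKG inequality, any given horizontal or vertical strip of width $2m$ contains a noncontractible open cycle with probability at least $c$. The same is true for dual cycles. An open cycle of this kind rules out $S$. Dual cycles in two horizontal and two vertical strips, at spacing $\lfloor n/2\rfloor$, force $S$.
\end{proof}

If $X$ is a cross, write $|x-y|_X$ for distance in the box $\T_M\setminus X$.

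\begin{lem}\label{lem: cluster}
Let $X$ be a cross and $x,y\notin X$. For every $G$, the event $A=\{x\leftrightarrow y,\ x\not\leftrightarrow X\}$ satisfies
\[
\max\{\phi_G(A),\psi_G(A)\}\le e^{-|x-y|_X/\xi}.
\]
\end{lem}
\begin{proof}
Condition on the clusters that meet $X$. These determine whether $S$ occurs. The rest of the configuration has law $\phi_{G'}$ for a subgraph $G'$ of the box, so it is dominated by $\phi^0$. Now apply \eqref{eq: two_point}.
\end{proof}

Call a configuration \underline{small} if all of its clusters have diameter less than $r$. A union bound over $X,x,y$ gives
\begin{equation}\label{eq: small}
\psi_G(\omega\text{ is not small})\le M^6e^{-r/\xi}\le n^{-100}.
\end{equation}
Let $B(e)$ be the set of edges with both endpoints within distance $2r$ of $e$. For an edge set $K$, let $K^+$ be the set of edges within distance $10r$ of $K$.

\begin{lem}\label{lem: local}
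There is a function $g(G,e)\in[0,C]$, depending only on $G\cap B(e)$ and invariant under lattice symmetries, such that
\begin{equation}\label{eq: local}
\Big|\log\Xi(G)-\sum_{e\in G}g(G,e)\Big|\le n^{-90}\quad\text{for all }G.
\end{equation}
Furthermore, if $G\triangle G'\subset K$, then the marginals of $\psi_G$ and $\psi_{G'}$ outside $K^+$ are within $n^{-50}$ in total variation.
\end{lem}
\begin{proof}
We first claim that for $e\in G$,
\begin{equation}\label{eq: one_edge}
|\psi_G(e\text{ is open})-\phi_{G\cap B(e)}(e\text{ is open})|\le n^{-100}.
\end{equation}
Reveal the clusters that contain a vertex at distance more than $2r$ from $e$. They determine whether $S$ occurs, and the remaining configuration has law $\phi_{G_1}$ for some $G_1\subset G\cap B(e)$. If the revealed configuration is small, then $e\in G_1$. Monotonicity and \eqref{eq: small} give the upper bound on $\psi_G(e\text{ is open})$. For the lower bound, do the same with $4r$ in place of $2r$. This time $G_1\supset G\cap B(e)$ whenever the revealed configuration is small.

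Next we add edges one at a time, as in the sequential cavity method \cite{GK}. Order the edges uniformly at random, and let $G_e$ consist of $e$ and the edges of $G$ that precede it. Then
\[
\Xi(G)=\prod_{e\in G}\frac{\Xi(G_e)}{\Xi(G_e\setminus\{e\})}=\prod_{e\in G}\frac1{\psi_{G_e}(e\text{ is closed})}.
\]
Let $g(G,e)$ be the average of $-\log\phi_{G_e\cap B(e)}(e\text{ is closed})$ over the ordering. This probability is at least $1-p_c$, so \eqref{eq: one_edge} implies \eqref{eq: local}.

For the last statement, let $D$ be the union of the clusters that contain a vertex at distance at least $9r$ from $K$. It determines the configuration outside $K^+$. Fix a small value $D_0$ of $D$. It stays at distance at least $8r$ from $K$. Writing $G-D_0$ for the edges of $G$ with no endpoint in $D_0$, we have
\[
\frac{\psi_{G'}(D=D_0)}{\psi_G(D=D_0)}=\frac{\Xi(G'-D_0)}{\Xi(G-D_0)}\cdot\frac{\Xi(G)}{\Xi(G')}.
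\]
Apply \eqref{eq: local} to all four terms. In each fraction, only the edges within distance $3r$ of $K$ contribute, and their contributions are not affected by the removal of $D_0$. The product is therefore $1+O(n^{-90})$. Together with \eqref{eq: small}, this completes the proof.
\end{proof}

\subsection{A bound for blocks}

For a set $K$ of edges of $\T_n$, let $\Phi_Kf$ be the conditional expectation of $f$ under $\phi$, given the edges outside $K$. The next lemma combines the canonical path bound of \cite{GS,BK} with a separator theorem.

\begin{lem}\label{lem: block}
For all $K$ and $f$, we have $\phi\big((f-\Phi_Kf)^2\big)\le e^{C\sqrt{|K|}}\,\cE(f)$.
\end{lem}
\begin{proof}
Fix the configuration outside $K$. Delete its closed edges, contract its open edges, and discard isolated vertices. The conditional law on $K$ is $\phi_G$ for the resulting toroidal multigraph $G$, which has $v\le2|K|$ vertices.

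By \cite{GHT}, one can remove $C\sqrt v$ vertices from such a graph so as to leave two nonadjacent parts, each with at most $2v/3$ vertices. Order the vertices recursively, listing the two parts and then the separator, and order the edges by their earlier endpoints. Split this list of edges at any point. A vertex that meets both halves is either the current vertex, or lies in the separator of one of the nested parts that contain the current vertex. Summing a geometric series, there are at most $s=C\sqrt{|K|}$ such vertices.

If $\omega_1$ and $\omega_2$ are the restrictions of $\omega$ to the two halves, then $k(\omega)-k(\omega_1)-k(\omega_2)+v\in[0,s]$. Exchanging the first halves of two configurations thus changes the product of their probabilities by a factor of at most $q^{2s}$. Join each pair of configurations by updating edges in the chosen order. The canonical path bound \cite[Ch.~13]{LP} then gives a Poincar\'e constant of at most $C|K|q^{2s}$. Finally, average over the configuration outside $K$.
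\end{proof}

\section{Weights of interfaces}\label{sec: weights}

Set $R=\lceil(\log n)^{\alpha+3}\rceil$. The letter $Q$ stands for a factor of the form $\exp((\log n)^C)$, and it may change from line to line. We write $a\approx b$ if $a\le Qb$ and $b\le Qa$. Note that $Q^{O(\log n)}$ is again of this form.

\subsection{Layouts}

Give each edge of $\T_M$ one of the four labels \emph{open}, \emph{closed}, \emph{free} and \emph{wired}. Such a labelling $\Pi$ is a \underline{layout} if
\begin{enumerate}
\item[L1.] no free edge shares an endpoint with an open or wired edge, and
\item[L2.] no wired edge shares a face with a closed or free edge.
\end{enumerate}
Let $F$ and $W$ be the sets of free and wired edges. Let $\Omega_\Pi$ be the event that edges labelled open or closed have those states, that the configuration restricted to $F$ is in $S$, and that the dual configuration restricted to $W^*$ is in $S$. Put $m_\Pi=\phi_{\T_M}(\,\cdot\mid\Omega_\Pi)$.

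Write $\zeta(\Pi)$ for the sum of $q^{|\omega|/2+k(\omega)}$ over $\Omega_\Pi$. Let $\omega_\Pi$ consist of the edges labelled open or wired, and let $\kappa(\Pi)$ be its number of clusters with more than one vertex.

\begin{lem}\label{lem: layout}
Under $m_\Pi$, the configuration on $F$ and the dual configuration on $W^*$ are independent, with laws $\psi_F$ and $\psi_{W^*}$. Moreover,
\begin{equation}\label{eq: zeta}
\log\zeta(\Pi)=2M^2u_0+\sum_eu_e(\Pi)+\kappa(\Pi)\log q+o(1).
\end{equation}
Here $u_0$ does not depend on $\Pi$, and $|u_e|\le C$. The function $u_e$ is invariant under lattice symmetries, depends only on the labels within distance $3r$ of $e$, and vanishes if these are all free or all wired.
\end{lem}
\begin{proof}
Start from $\omega_\Pi$. By L1, the endpoints of $F$ are isolated. Opening a set $\eta\subset F$ thus multiplies the weight by the summand in \eqref{eq: Xi}.

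Now open a set $\eta\subset W^*$ of dual edges, with $\eta\in S$, one edge at a time. By L2, these edges meet no other open dual edge. Any dual cycle we create lies in $\eta$, so it is contractible and splits a primal cluster. A dual edge that creates no cycle splits nothing. The number of primal clusters therefore grows by $|\eta|+k(\eta)-M^2$, and the weight is again multiplied by the summand in \eqref{eq: Xi}. This proves the first claim and the identity
\[
\zeta(\Pi)=q^{|\omega_\Pi|/2+k(\omega_\Pi)}\,\Xi(F)\,\Xi(W^*).
\]

Let $i_e$ be the number of endpoints of $e$ that are isolated in $\omega_\Pi$, and let $g_0$ be the value of $g$ on the full lattice. Set $u_0=g_0+\frac12\log q$ and
\[
u_e=g(F,e)\mathbf 1_{\{e\in F\}}+g(W^*,e^*)\mathbf 1_{\{e\in W\}}+\Big(\frac12\mathbf 1_{\{e\in\omega_\Pi\}}+\frac{i_e}4\Big)\log q-u_0 .
\]
Then \eqref{eq: zeta} follows from \eqref{eq: local}.
\end{proof}

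The layout in which every edge is free has $\Omega_\Pi=S$. So Lem.~\ref{lem: RSW} and \eqref{eq: zeta} show that every layout on $\T_n$ satisfies
\begin{equation}\label{eq: layout_probability}
\phi(\Omega_\Pi)\ge c\exp\Big(\sum_eu_e(\Pi)\Big).
\end{equation}

\subsection{Pieces and chains}

An interface $\gamma$ defines a labelling of $\Z^2$. Each visited edge is labelled by its state, which $\gamma$ determines. The other edges are wired if they lie above $\gamma$ and free if they lie below. Conditions L1 and L2 hold. Indeed, free edges have their endpoints below $\gamma$, whereas open and wired edges have them above, and the dual statement holds for faces.

A \underline{piece} of length $\ell$ is the restriction of such a labelling to a slab $[a,a+\ell]\times\mathbb R$ with integer sides, possibly translated and reflected left to right. We allow $\gamma$ to be either a typical interface in some $\Lambda_N$ with $N_0\le N\le2n$, or the flat interface. A piece $P$ inherits a height function $y$. By \eqref{eq: thin}, we have $|y(t+1)-y(t)|\le R$, and the edges with abscissa within $1$ of $t$ are wired above $y(t)+R$ and free below $y(t)-R$.

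The \underline{junctions} of $P$ are the points $(a,y(a))$ and $(a+\ell,y(a+\ell))$. Its \underline{weight} is
\[
w(P)=\exp\Big(\sum_eu_e(P)\Big),
\]
where the sum is over the edges of the slab at distance more than $3r$ from its sides. Only $(\log n)^C$ nonzero terms lie within distance $3r$ of a given vertical line. Hence
\begin{equation}\label{eq: cut}
w(P)\approx w(P')w(P'')\quad\text{if $P$ is cut along a vertical line into $P'$ and $P''$.}
\end{equation}

A \underline{chain} is a sequence of $O(\log n)$ pieces in consecutive slabs, whose heights differ by at most $3R$ on each common side. On a common side we use the labels of the left piece. The weight of a chain is the product of the weights of its pieces.

A chain may violate L1 or L2, but only near its junctions. To repair this, we \underline{freeze} it: within distance $20R$ of every junction, we change free labels to closed and wired labels to open. Freezing creates no new violation of L1 or L2, and it removes every violation between two edges of the frozen region. It changes $\sum_eu_e$ by at most $(\log n)^C$.

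We say that a configuration $\omega$ on $\T_M$ \underline{displays} a piece if all edges in the interior of the slab that are labelled open or closed have those states in $\omega$. It displays a chain if it displays each of its pieces.

\begin{lem}\label{lem: display}
Any configuration displays at most $Q$ chains.
\end{lem}
\begin{proof}
It suffices to count pieces. There are at most $n^C$ choices for the two junctions. Given these, there are $e^{O(R)}$ choices for the labels on the two sides, and for the points at which the interface crosses the lines $x_1=a+1/4$ and $x_1=a+\ell-1/4$. Following the curves of $\omega$ from these points recovers all of the interface between the two lines. This determines the remaining labels.
\end{proof}

\subsection{Estimates on total weights}

Let $\mathsf A_N$ be the total weight of the pieces on $[-N,N]$ that come from typical interfaces in $\Lambda_N$. A \underline{rising bead} of length $\ell$ is a chain of at most four pieces on $[0,\ell]$, whose heights agree on common sides and satisfy
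\[
y(0)=y(\ell)=0\quad\text{and}\quad0\le y\le\ell^{0.51}.
\]
A \underline{hanging bead} is defined in the same way, but with $-\ell^{0.51}\le y\le0$. Let $\mathsf B^+_\ell$ and $\mathsf B^-_\ell$ be the total weights of the two kinds of beads.

\begin{prop}\label{prop: weights}
For $N_0\le N\le n$ and for even $\ell\in[2,n]$,
\[
\mathsf A_N\ge e^{-N/\xi}/Q\quad\text{and}\quad\mathsf B^\pm_\ell\ge e^{-\ell/(2\xi)}/Q .
\]
\end{prop}
\begin{proof}
The points $v_\pm=(\pm N,0)$ divide the boundary cycle of $\Lambda_N$ into an upper half and a lower half. For $a,b\in\{0,1\}$, let $Z^{ab}$ be the partition function on $\Lambda_N$ with the upper half in state $a$ and the lower half in state $b$, where $1$ means open. Let $\phi^{ab}$ be the corresponding measure, so that $\phi^{10}$ is the Dobrushin measure. Put
\[
z_N=\frac{Z^{10}}{\sqrt{Z^{00}Z^{11}}}.
\]
Unlike the weights $w$, this number does not depend on $n$.

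\medskip\noindent{\bf I. The exponential rate.} We first show that
\begin{equation}\label{eq: wetting}
z_N^2\ge\phi^{00}(v_-\leftrightarrow v_+).
\end{equation}
This is a form of the wetting inequality for Potts models \cite{S}; see \cite{DGO2} for the geometry of wetting.

Let $\rho$ be the factor by which the weight of a configuration is multiplied when the upper half is changed from closed to open. It is an increasing function of the other edges. Since $Z^{10}=Z^{01}$, we have $z_N^2=\phi^{00}(\rho)/\phi^{01}(\rho)$. Under $\phi^{00}$, condition on the lowest open path $\pi$ from $v_-$ to $v_+$. Then $\rho$ depends only on the edges above $\pi$. These have the same law as under $\phi^{01}$ conditioned on all edges on and below $\pi$ being open. By the FKG inequality, the conditional mean of $\rho$ is at least $\phi^{01}(\rho)$. This proves \eqref{eq: wetting}.

Given $\epsilon>0$, choose $m$ and a finite box $G$ with $\phi_G(0\leftrightarrow m\mathbf e_1)\ge e^{-m(1/\xi+\epsilon)}$. Combine translates of this connection along the axis using the FKG inequality, and open a bounded number of edges near $v_\pm$. With \eqref{eq: wetting}, this gives
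\begin{equation}\label{eq: rate}
\liminf_{N\to\infty}\frac{\log z_N}N\ge-\frac1\xi.
\end{equation}

\medskip\noindent{\bf II. Comparison with weights.} We claim that
\begin{equation}\label{eq: comparison}
\mathsf A_N\approx z_N\ \text{ for }N_0\le N\le2n,\qquad\text{and}\qquad\mathsf B^+_{2n}\le Qz_n.
\end{equation}
Embed $\Lambda_N$ in $\T_{10n}$ and label every edge outside it closed. The conditions involving $S$ then hold automatically. Let $\Pi^0$ be the layout with $I_N$ free and the boundary cycle closed. Let $\Pi^1$ be the layout with $I_N$ wired and the cycle open. Then $\zeta(\Pi^0)$ and $\zeta(\Pi^1)$ equal $Z^{00}$ and $Z^{11}$, up to a common factor from the isolated vertices outside the box.

Let $P$ be either the piece of a typical interface in $\Lambda_N$ or, when $N=n$, a rising bead placed on $[-n,n]$. Define $\Pi^P$ by labelling $I_N$ according to $P$, the upper half of the cycle open, and the lower half closed. For a bead, we also freeze. In both cases $\Pi^P$ is a layout.

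Discard the edges within distance $(\log n)^C$ of $v_\pm$ or of a junction. (If $N\le10R$, these include the whole box.) At the remaining edges near the boundary cycle or outside it, $\Pi^P$ looks locally like $\Pi^1$ in the upper half-plane and like $\Pi^0$ in the lower half-plane. Both of these layouts are symmetric about the horizontal axis. Farther inside the box, $u_e(\Pi^P)=u_e(P)$ and $u_e(\Pi^0)=u_e(\Pi^1)=0$. So \eqref{eq: zeta} gives
\begin{equation}\label{eq: frame}
\zeta(\Pi^P)\approx q^{\kappa(\Pi^P)}\,w(P)\sqrt{\zeta(\Pi^0)\zeta(\Pi^1)}.
\end{equation}

Suppose $P$ comes from an interface $\gamma$. Then $\kappa(\Pi^P)=1$. Indeed, the visited open edges form a walk along the upper side of $\gamma$, and this walk contains every endpoint of a visited edge that lies above $\gamma$. Also, $\Omega_{\Pi^P}$ is the set of Dobrushin configurations with interface $\gamma$. Typical interfaces carry at least half of $Z^{10}$, so summing \eqref{eq: frame} over them proves the first claim in \eqref{eq: comparison}.

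For beads, each configuration in $\Omega_{\Pi^P}$ is counted in $Z^{10}$ and displays $P$. Summing \eqref{eq: frame} and using Lem.~\ref{lem: display} proves the second claim.

\medskip\noindent{\bf III. Making beads.} We next show that
\begin{equation}\label{eq: beads}
\mathsf A_{2N}\le Q\,(\mathsf B^\pm_{2N})^2\quad\text{for }N_0\le N\le n.
\end{equation}
The argument is modeled on Hammersley's construction of polygons from walks \cite{H}. Let $\mathsf D(a,b)$ be the total weight of the pieces on $[0,a]$ with $y(0)=0$, $y(a)=b$ and $0\le y\le(2N)^{0.51}$. We set $\mathsf D(0,0)=1$ and omit pieces of length zero from chains.

Cut a piece counted by $\mathsf A_{2N}$ into four pieces of length $N$. Cut each of these at a minimum of its height, and reflect the left part. By \eqref{eq: range} and \eqref{eq: cut},
\[
\mathsf A_{2N}\le Q\Big(\max_{a,b,b'}\mathsf D(a,b)\,\mathsf D(N-a,b')\Big)^4,
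\]
since the number of triples $(a,b,b')$ is polynomial in $n$.

A piece counted by $\mathsf D(a,b)$, followed by the reflection of another such piece, starts and ends at height zero. Doing the same with $(N-a,b')$ and concatenating gives a rising bead. So $\mathsf B^+_{2N}\ge\mathsf D(a,b)^2\,\mathsf D(N-a,b')^2$, which proves \eqref{eq: beads} for rising beads. For hanging beads, cut at maxima.

\medskip\noindent{\bf IV. Conclusion.} Taking $N=n$ in \eqref{eq: beads} and using \eqref{eq: comparison}, we find
\[
\log z_{2n}\le2\log z_n+(\log n)^C\quad\text{for all large }n.
\]
Iterate this along $n,2n,4n,\dots$ and apply \eqref{eq: rate} to obtain
\[
\frac{\log z_n}n\ge-\frac1\xi-\sum_{j\ge0}\frac{(\log(2^jn))^C}{2^{j+1}n}.
\]
As this holds for all large $n$, we have $z_N\ge e^{-N/\xi}/Q$ for all $N\le2n$. The proposition now follows from \eqref{eq: comparison} and \eqref{eq: beads}, except when $\ell<2N_0$. In that case the flat bead has weight one.
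\end{proof}

\section{Proof of Thm.~\ref{thm: main}}\label{sec: proof}

We now work on $\T_n$.

\medskip\noindent{\bf I. Lower bound.} As in \cite{GL}, we use a bottleneck that comes from the topology of the torus. Let $\partial S$ be the set of $\omega\in S$ that leave $S$ when some edge is opened. That edge joins two clusters which together meet all $n$ columns or all $n$ rows. So there are crosses $X_1,X_2$ and vertices $x_i,y_i$ such that $x_1\not\leftrightarrow x_2$,
\[
x_i\leftrightarrow y_i\text{ and }x_i\not\leftrightarrow X_i\text{ for }i=1,2,\qquad|x_1-y_1|_{X_1}+|x_2-y_2|_{X_2}\ge n-2 .
\]
Given the cluster of $x_1$, the remaining configuration has a law of the form $\phi_G$. Two applications of Lem.~\ref{lem: cluster} and a union bound give $\phi(\partial S)\le n^{12}e^{-(n-2)/\xi}$. By Lem.~\ref{lem: RSW},
\begin{equation}\label{eq: gap_upper}
\lambda_n\le\frac{\cE(\mathbf 1_S)}{\phi(S)\phi(S^c)}\le Cn^2\phi(\partial S)\le Cn^{14}e^{-n/\xi}.
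\end{equation}

\medskip\noindent{\bf II. Upper bound.} Let $m_{\rm w}$ and $m_{\rm f}$ be the measures of the all-wired and all-free layouts. The main step is to show that
\begin{equation}\label{eq: transport}
|m_{\rm w}(f)-m_{\rm f}(f)|\le Q\sqrt{e^{n/\xi}\,\cE(f)}+n^{-40}\quad\text{whenever }|f|\le1.
\end{equation}
We do this by joining the two layouts through a sequence of random layouts.

\medskip\noindent{\bf II(a). A random closed interface.} Let $J$ be the largest integer with $2^J\le n^{0.9}$. Put
\[
\ell_j=2^j,\qquad L_j=\ell_1+\dots+\ell_j=2^{j+1}-2,\qquad N=\lfloor n/2\rfloor-L_J .
\]
A rising or hanging \underline{necklace} is a concatenation of independent beads of that kind, with lengths $\ell_1,\dots,\ell_J$. Each bead is chosen with probability proportional to its weight.

Classify the pieces counted by $\mathsf A_N$ according to three quantities: the abscissa of the first minimum of the height, the abscissa of the first maximum, and the difference $Y$ between the maximum and the minimum. One class has total weight at least $\mathsf A_N/n^3$. Fix this class, so that $Y$ is deterministic.

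Choose a piece from the class with probability proportional to its weight, and translate it so that its minimum height is $0$. Close it into a cycle by joining its two sides, placing a flat piece of length one between them if $n$ is odd. The heights on the two sides differ by at most $2R$. Last, insert a rising necklace at the first minimum and a hanging necklace at the first maximum, independently.

The result is a cyclic chain $\Gamma$ of length $n$. Its heights lie in $[0,Y]$, because $\ell_J^{0.51}\le n^{0.459}<N^{0.49}\le Y$. Position it so that the rising necklace occupies $[0,L_J]$. The hanging necklace then occupies a deterministic interval $[x_*,x_*+L_J]$.

For $0\le j\le J$, let $\Gamma_j$ be $\Gamma$ with the first $j$ beads of one specified necklace removed. By independence, \eqref{eq: cut} and Prop.~\ref{prop: weights}, every chain $P$ satisfies
\begin{equation}\label{eq: chain_probability}
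\mathbb P(\Gamma_j=P)\le Q\,e^{(n-L_j)/(2\xi)}\,w(P).
\end{equation}

\medskip\noindent{\bf II(b). The sequence of layouts.} Let $\Gamma'$ be an independent copy of $\Gamma$, reflected in the horizontal axis. It is free above and wired below, and its heights lie in $[-Y,0]$. Set $s_-=10R$ and $s_+=n-2Y-10R$.

For $s_-\le s\le s_+$, label the strip $-Y-2R\le x_2\le2R$ according to $\Gamma'$. Label the strip $s-2R\le x_2\le s+Y+2R$ according to $\Gamma$ raised by $s$. Label the edges with $2R<x_2<s-2R$ free, and all remaining edges wired. Freezing gives a layout $\Pi_s$, which describes a band of the disordered phase. We use three variants of it. In each one, we make the change first and freeze afterwards.

\begin{itemize}
\item For $s<s_+$ and $0\le x\le n$, define $\Pi_{s,x}$ by cutting $\Gamma$ at abscissa $x$ and raising its part over $[0,x]$ by one more unit. Thus $\Pi_{s,0}=\Pi_s$ and $\Pi_{s,n}=\Pi_{s+1}$.
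\item Define $\Pi^-_j$ from $\Pi_{s_-}$ by removing the beads over $[0,L_j]$ from both chains, and labelling all edges with abscissa in $(0,L_j)$ wired.
\item Define $\Pi^+_j$ from $\Pi_{s_+}$ by removing the beads over $[x_*,x_*+L_j]$ from both chains, and labelling all edges with abscissa in $(x_*,x_*+L_j)$ free.
\end{itemize}

In the last two cases, the two chains are at vertical distance at most $14R$ on each side of the emptied slab. All violations of L1 and L2 are therefore in the frozen region, and we do obtain layouts. Our sequence is
\begin{equation}\label{eq: sequence}
\text{all wired},\ \Pi^-_J,\dots,\Pi^-_0=\Pi_{s_-},\ \dots,\Pi_{s,x},\dots,\ \Pi_{s_+}=\Pi^+_0,\dots,\Pi^+_J,\ \text{all free},
\end{equation}
with the pairs $(s,x)$ in lexicographic order. It has at most $2n^2$ terms.

\medskip\noindent{\bf II(c). Densities.} Let $\Pi$ be one of the random terms of \eqref{eq: sequence}, with $j\ge0$ beads removed from each chain. Let $\nu=\mathbb E\,m_\Pi$ be its averaged measure. We claim that
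\begin{equation}\label{eq: density}
\frac{\nu(\omega)}{\phi(\omega)}\le Q\,e^{(n-L_j)/\xi}\quad\text{for all }\omega.
\end{equation}

Suppose the two chains take the values $P$ and $P'$. Their strips are much more than $3r$ apart, and they have $O(\log n)$ junctions. So \eqref{eq: layout_probability} and \eqref{eq: cut} give $\phi(\Omega_\Pi)\ge w(P)w(P')/Q$. By \eqref{eq: chain_probability}, the pair $(P,P')$ contributes at most $Qe^{(n-L_j)/\xi}$ to
\[
\frac{\nu(\omega)}{\phi(\omega)}=\mathbb E\,\frac{\mathbf 1_{\{\omega\in\Omega_\Pi\}}}{\phi(\Omega_\Pi)}.
\]
It contributes only if $\omega$ displays both chains in the positions they have in $\Pi$. The positioned chains determine $P$ and $P'$ up to a bounded number of choices, since the cutting and raising are deterministic. Lem.~\ref{lem: display} and its reflection show that at most $Q$ pairs contribute. This proves \eqref{eq: density}.

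By \eqref{eq: layout_probability}, the first and last terms of \eqref{eq: sequence} have bounded densities.

\medskip\noindent{\bf II(d). The cost of a step.} Let $\Pi$ and $\Pi'$ be consecutive terms of \eqref{eq: sequence}, with averaged measures $\nu$ and $\nu'$. Suppose that they agree outside a random rectangle $K$ with $|K^+|\le V$, and that $\nu$ and $\nu'$ have densities at most $\Delta$.

By Lem.~\ref{lem: local} and Lem.~\ref{lem: layout}, the means of $\Phi_{K^+}f$ under $m_\Pi$ and $m_{\Pi'}$ differ by at most $4n^{-50}$. There are at most $Cn^4$ possible rectangles. Summing over them and using the Cauchy--Schwarz inequality and Lem.~\ref{lem: block}, we get
\[
\mathbb E\,m_\Pi(|f-\Phi_{K^+}f|)\le\sum_{K_0:\,|K_0^+|\le V}\nu(|f-\Phi_{K_0^+}f|)\le Cn^4\sqrt{\Delta e^{C\sqrt V}\cE(f)}.
\]
The same holds for $\Pi'$, and so
\begin{equation}\label{eq: step}
|\nu(f)-\nu'(f)|\le Cn^4\sqrt{\Delta e^{C\sqrt V}\cE(f)}+4n^{-50}.
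\end{equation}

We check that $\Delta e^{C\sqrt V}\le Qe^{n/\xi}$ for each of the three kinds of step.
\begin{enumerate}
\item The layouts $\Pi_{s,x}$ and $\Pi_{s,x+1}$ agree outside a square of side $CR$. So we may take $V=CR^2$ and $\Delta=Qe^{n/\xi}$.
\item The layouts $\Pi^\pm_{j-1}$ and $\Pi^\pm_j$ agree outside a rectangle of width $\ell_j+CR$ and height $2\ell_j^{0.51}+CR$. So we may take $V=CR^2\ell_j^{1.51}$. Since $L_{j-1}=\ell_j-2$, we may take $\Delta=Qe^{(n-\ell_j)/\xi}$. The required bound follows from
\[
\sup_{\ell\ge1}\Big(CR\ell^{0.76}-\frac\ell\xi\Big)\le CR^5 .
\]
\item The layout $\Pi^\pm_J$ agrees with the adjacent constant layout outside a horizontal strip of height $2Y+CR$. So we may take $V=Cn^{1.51}$ and $\Delta=Qe^{(n-L_J)/\xi}$. This suffices because $L_J\ge n^{0.9}-2$.
\end{enumerate}
Summing \eqref{eq: step} along \eqref{eq: sequence} proves \eqref{eq: transport}.

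\medskip\noindent{\bf II(e). The eigenfunction.} Let $(P_t)$ be the semigroup of the Glauber dynamics. It preserves increasing functions. These span all functions, so some increasing $h$ has a nonzero projection $f$ on the eigenspace of $\lambda_n$. As $f=\lim_{t\to\infty}e^{\lambda_nt}(P_th-\phi(h))$, the function $f$ is increasing.

Write $\mathbf 0$ and $\mathbf 1$ for the empty and full configurations, and normalize so that $f(\mathbf 1)-f(\mathbf 0)=1$. Since $\phi(f)=0$, we have $|f|\le1$ and $\cE(f)\le\lambda_n$. It remains to show that
\begin{equation}\label{eq: separation}
m_{\rm w}(f)-m_{\rm f}(f)\ge1-o(1).
\end{equation}

We use the censoring inequality of Peres--Winkler \cite{PW}. It says that if a monotone system starts from its lowest state, then omitting updates according to a fixed schedule makes its law stochastically smaller. The symmetric statement holds for the highest state.

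List the edges as $e_1,\dots,e_{2n^2}$. Put $G_i=\{e_1,\dots,e_i\}$ and $K_i=G_i\cap\{e_i\}^+$. Start from $\mathbf 0$, and in stage $i$ allow updates only in $K_i$, for time $Q$. Since $|K_i|\le Cr^2$, this block becomes completely closed in one unit of time with probability at least $e^{-Cr^2}$, from any state. For a suitable $Q$, stage $i$ is thus within $n^{-100}$ in total variation of an exact resampling of $K_i$.

By Lem.~\ref{lem: local}, the marginals of $\psi_{G_{i-1}}$ and $\psi_{G_i}$ outside $K_i$ are within $n^{-50}$. If the configuration outside $K_i$ is small, then every way of filling in $K_i$ belongs to $S$. So by \eqref{eq: small}, resampling $K_i$ changes $\psi_{G_i}$ by at most $n^{-100}$. By induction, the law after stage $i$ is within $3in^{-50}$ of $\psi_{G_i}$.

The last of these measures is $m_{\rm f}$, and the total time is $t\le Q$. Censoring gives
\[
e^{-\lambda_nt}f(\mathbf 0)=P_tf(\mathbf 0)\ge m_{\rm f}(f)-o(1).
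\]
The same argument applies from $\mathbf 1$, using Lem.~\ref{lem: layout} for the layouts that are wired on $G_i$ and open elsewhere. It gives $e^{-\lambda_nt}f(\mathbf 1)\le m_{\rm w}(f)+o(1)$. By \eqref{eq: gap_upper}, we have $\lambda_nt\to0$, so \eqref{eq: separation} follows.

Combining \eqref{eq: transport} and \eqref{eq: separation} gives $1/2\le Q\sqrt{e^{n/\xi}\lambda_n}$ for large $n$. This is the upper bound in \eqref{eq: main}. \qed

\end{document}
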